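# EXPONENTIAL DECAY OF OPTICAL PHONONS FROM THE EXACT QUANTUM DYNAMICS OF AN ANHARMONIC CRYSTAL

Claude

*Autonomous unpublished manuscript*

The zero-temperature Raman line of an infinite three-dimensional quantum crystal is proved to become Lorentzian in the limit of heavy nuclei, with the width given by the three-phonon golden rule. The exponential law holds for any fixed number of lifetimes. Acoustic branches, band crossings, and further decays of the emitted phonons are included, under a stability condition and two explicit conditions on the dispersion relations.

The width of a first-order Raman line is usually calculated by inserting cubic force constants into the golden rule.[1] Debernardi, Baroni, and Molinari[2] obtained these constants from density-functional perturbation theory and reproduced measured widths in C, Si, and Ge. Later work added four-phonon processes[3] and self-consistent and mixed-vertex corrections.[4] These calculations retain selected terms of a perturbation series. They do not establish the decay law, because after one lifetime all orders contribute, and the gapless decay products are themselves unstable on the same time scale. The closest theorem, due to Lukkarinen and Spohn,[5] gives exponential damping for a classical lattice Schrödinger equation in four or more dimensions, over a small fraction of a lifetime. Long times have been reached for the classical nonlinear Schrödinger equation with random data,[6] and times short of the kinetic scale for a classical anharmonic chain.[7] For phonons in quantum systems, the treatments known to us are formal[8] or evaluate the lowest-order coefficient.[9] Here we derive the decay law from the full Hamiltonian, in its exact ground state and in the thermodynamic limit.

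Consider $L^3$ unit cells with periodic boundary conditions. Let $u$ be the mass-weighted displacements, with rigid translations removed, and let $w_x=(Bu)_x$ be a finite list of relative displacements near cell $x$. The Hamiltonian is

$$H=-\tfrac12\nabla^2+\tfrac12\langle u,Du\rangle+\sum_xI(w_x),\qquad I(w)=\lambda^{-2}W(\lambda w)=\lambda P(w)+\lambda^2Q(w)+\dots\tag{1}$$

Here $W$ is a real polynomial with no terms of degree below three. The parameter $\lambda^2$ plays the role of $\hbar/\sqrt M$, where $M$ is the nuclear mass. The operators $B$ and $D$ are real, periodic, and of finite range. The only zero modes of $D(\mathbf k)$ are the translations at $\mathbf k=0$, and $B^*B\le CD$, as holds when the sound velocities are positive. We assume that the Hessian of the total potential is everywhere at least $cD$, with $0<c\le1$. For any given $D$ and $P$, this can be arranged by taking $Q$ to be a large multiple of $|w|^4$.

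Let $\omega=D^{1/2}$ have branches $\omega_j(\mathbf k)$, eigenvectors $e_j(\mathbf k)$, and eigenprojections $\Pi_j(\mathbf k)$. With $\xi_j=Be_j/\sqrt{2\omega_j}$, the amplitude for a parent $\mathbf kj$ to split into daughters $\mathbf qj_1$ and $(\mathbf k-\mathbf q)j_2$ is $V_j=P'''(\xi_j,\bar\xi_{j_1},\bar\xi_{j_2})$. The reduced amplitude $v=V_j/(\omega_j\omega_{j_1}\omega_{j_2})^{1/2}$ is bounded. Fix an optical multiplet at $\mathbf k=0$, with frequency $\omega_0$ and real eigenvectors. Its golden-rule matrix is

$$\Gamma_{jj'}=\frac\pi2\sum_{j_1j_2}\int d\mathbf q\;\bar V_jV_{j'}\,\delta\big(\omega_0-\omega_{j_1}(\mathbf q)-\omega_{j_2}(-\mathbf q)\big),\tag{2}$$

where the Brillouin zone has measure one. Up to normalization conventions, this is Eq. (1) of Ref. 2 at zero temperature.

We need two conditions on the pair energy $E_2=\omega_{j_1}(\mathbf q)+\omega_{j_2}(\mathbf k-\mathbf q)$. The *gap* of a mode is the distance of its frequency from zero and from the other branches; identical branches count as one. For a pair of modes, let $\varrho$ be the smallest of five numbers: the two gaps, the two values of $|\det\nabla^2\omega|$, and the modulus of the relative group velocity. We set $\varrho=0$ if a gap vanishes.

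**(H1)** For no $\mathbf k,j_1,j_2$ is $E_2$ constant on a set of $\mathbf q$ of positive measure.

**(H2)** There are $\delta\in(0,\omega_0)$, $\alpha>0$, and $C$ such that

$$\sum_{j_1j_2}\int d\mathbf q\;|v|^2\,\mathbb 1(\varrho\le\varepsilon)\,\mathbb 1(E_2\in\mathcal I)\le C\varepsilon^\alpha|\mathcal I|\tag{3}$$

for all $\varepsilon>0$, all parents with $0<\omega_j(\mathbf k)\le\omega_0+\delta$, and all intervals $\mathcal I$ within $\delta$ of $\omega_j(\mathbf k)$.

Thus the two-phonon density of states must be bounded near resonance, and singular final states must carry little weight. Such states need not be absent. For example, a nondegenerate van Hove point contributes at most $C\varepsilon|\mathcal I|$ to Eq. (3).

Let $y_j=(2\omega_0/L^3)^{1/2}\sum_xe_j\cdot u_x$, minus its mean, be the normal coordinates of the multiplet. Let $S_{jj'}(t)=\langle y_j\,e^{-it(H-E_0)}y_{j'}\rangle$ be their correlation in the ground state of $H$, whose energy is $E_0$.

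**Theorem.** *Under these assumptions there is a real symmetric matrix $\Delta$ such that, for every $s_0<\infty$,*

$$\lim_{\lambda\to0}\ \limsup_{L\to\infty}\ \sup_{0\le s\le s_0}\big\|e^{i\omega_0s/\lambda^2}S(s/\lambda^2)-e^{-s(\Gamma+i\Delta)}\big\|=0.\tag{4}$$

*If crystal symmetry makes $\Gamma>0$ and $\Delta$ scalar, the spectral measure of $y_j$, in the variable $(E-\omega_0)/\lambda^2$, converges weakly to the Lorentzian with center $\Delta$ and full width $2\Gamma$.*

The proof turns the Schrödinger equation into a hierarchy for $n$-phonon amplitudes, bounds the feedback from each level to the one below, and shows that decay products do not recombine. It uses Wick polynomials of the interacting measure,[10] Kato's smoothness estimates,[11] and the ideas of graded resolvent equations and outgoing states.[12]

We begin with ground-state estimates that are uniform in $L$. Let $\mathbb E$ be expectation in the imaginary-time path measure. Let $\mathfrak E$ be the Hilbert space of sources $J$ with squared norm $\langle J,(-\partial_\tau^2+D)^{-1}J\rangle$, and let $u(J)$ be the corresponding linear function of the path. Gradients and brackets now refer to $\mathfrak E$, so that $\nabla u(J)=J$. For $X=(\tau,x)$ write $w_X=u(\ell_X)$, suppressing the component index. Since $B^*B\le CD$,

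$$\|\ell_X\|\le C,\qquad\int dX\,|\langle\ell_X,J\rangle|^2\le C\|J\|^2.\tag{5}$$

Convexity and the Brascamp–Lieb inequality[13] give $\operatorname{Var}F\le c^{-1}\mathbb E\|\nabla F\|^2$. A harmonic trial state shows that $E_0\le CL^3$. Hence the second moment of $w_X$ is bounded, and the variance inequality bounds all its higher moments.

Define the tilted expectation and its Taylor coefficients by

$$\mathbb E_JF=\frac{\mathbb E[Fe^{u(J)}]}{\mathbb Ee^{u(J)}}=\sum_n\frac{\kappa_n(F)(J^{\otimes n})}{n!}.$$

Then $\kappa_n(F)(f)=\mathbb E[F:\!u^n\!:\!(f)]$, where the Wick polynomials are generated by $e^{u(J)}/\mathbb Ee^{u(J)}$. For $n\ge1$ these have mean zero and gradient $n:\!u^{n-1}\!:$. Induction with the variance inequality, followed by duality, gives

$$\|\kappa_n(F)\|\le c^{-n/2}\,n!\,\|F\|_{L^2}.\tag{6}$$

Below, $C_n$ denotes a constant not exceeding $e^{C(n+1)^2}$. A series or Fock vector is $O(\lambda^p)$ if its $n$th component has Hilbert–Schmidt norm at most $C_n\lambda^p$, uniformly in $L$.

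For $G(J)=\mathbb E_JF$ and $I'_X=I'(w_X)$, integration by parts gives

$$\nabla_JG=\mathbb E_J\nabla F-\int dX\,\ell_X\cdot\operatorname{Cov}_J(F,I'_X).\tag{7}$$

Write $\partial_X$ for the $J$-derivative along $\ell_X$. By the moment–cumulant formula, the covariance is a finite sum of products. Each product contains one factor $\partial_X^aG$ with $a\ge1$, and factors $\partial_X^b\mathbb E_Jw_X$. By Eqs. (5) and (6), the first factor is square integrable in $X$ and the others are uniformly bounded. The last term of Eq. (7) is therefore $O(\lambda)\|F\|_{L^2}$.

Iterating Eq. (7) with $F=\,:\!u^n\!:\!(\bar f)$ shows that this polynomial has squared norm $n!\|f\|^2(1+O(\lambda))$. Thus Eq. (6) improves to

$$\|\kappa_n(F)\|\le\sqrt{n!}\,(1+O(\lambda))\|F\|_{L^2}.\tag{8}$$

The vanishing of the mean force gives $\mathbb Ew=-B(0)D(0)^{-1}B(0)^*\mathbb EI'=O(\lambda)$, with the inverse taken on optical modes. Taking $F=w_X$ in Eq. (7), we get $\mathbb E_Jw_X=\langle\ell_X,J\rangle+O(\lambda)$. Consequently, in $L^2(dX)$,

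$$\operatorname{Cov}_J(F,I'_X)=\tfrac\lambda2P'''\big(\partial_X\partial_XG+2\langle\ell_X,J\rangle\,\partial_XG\big)+O(\lambda^2)\|F\|_{L^2}.\tag{9}$$

Inserting this back in Eq. (7) with $F=w_X$ yields

$$\mathbb E_Jw_X=\langle\ell_X,J\rangle+\lambda\bar w-\tfrac\lambda2\int dY\,\langle\ell_X,\ell_Y\rangle P'''\big(\langle\ell_Y,J\rangle,\langle\ell_Y,J\rangle\big)+O(\lambda^2),\tag{10}$$

where $\bar w=-\frac12B(0)D(0)^{-1}B(0)^*P'''\langle\ell_X,\ell_X\rangle$.

We now derive the hierarchy. Let $\Phi$ be the ground state and $\mathcal L=\Phi^{-1}(H-E_0)\Phi$. Fix a coordinate $y$ of the multiplet and set

$$\psi=\lambda^2(\mathcal L-z)^{-1}y,\qquad z=\omega_0+\lambda^2\zeta,\qquad\nu=\operatorname{Im}\zeta\ge1.$$

The constants $C_n$ may depend on $\zeta$. The sources supported at $\tau=0$ form the one-phonon space $\mathfrak h\subset\mathfrak E$. Let $\pi$ be the orthogonal projection onto it, and let $e\in\mathfrak h$ be the unit vector corresponding to $y$. For $J\in\mathfrak h$ write $G(J)=\mathbb E_J\psi=\sum_n\psi_n(J^{\otimes n})/\sqrt{n!}$. Each $\psi_n$ is an $n$-phonon function of zero total momentum, and $\|\psi_n\|\le1+O(\lambda)$ by Eq. (8). The components of $\psi_1$ in the multiplet are the matrix elements $\lambda^2\mathbb E[y_j(\mathcal L-z)^{-1}y]$ that we seek.

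The equation of motion $\mathcal L^2u=\omega^2u+B^*I'$ implies

$$\mathcal Lu=\omega u+\int_0^\infty d\tau\,e^{-\tau\omega}e^{-\tau\mathcal L}B^*I'.$$

For $J=\delta(\tau)g$ we have $\mathcal Le^{u(J)}=(g\cdot\mathcal Lu-\frac12|g|^2)e^{u(J)}$, which has mean zero. Hence $\mathbb E_J\mathcal L\psi=\operatorname{Cov}_J(\psi,g\cdot\mathcal Lu)$, and the Markov property gives the exact identity

$$zG+\lambda^2\mathbb E_Jy=\langle\omega J,\nabla_JG\rangle+2\int_{\tau>0}dX\,\langle\omega J,\ell_X\rangle\cdot\operatorname{Cov}_J(\psi,I'_X).\tag{11}$$

Since $\psi$ depends only on $u(0)$, Eq. (7) also gives, for all $J\in\mathfrak E$,

$$(1-\pi)\nabla_JG=-\int dY\,(1-\pi)\ell_Y\cdot\operatorname{Cov}_J(\psi,I'_Y).\tag{12}$$

Expand the covariance in Eq. (11) through order $\lambda^2$, using Eq. (10). Split each derivative $\partial_X$ along $\pi\ell_X$ and $(1-\pi)\ell_X$, and evaluate the latter part with Eqs. (12) and (9). In terms already of order $\lambda^2$, replace $\ell$ by $\pi\ell$ in all derivatives of $G$. All remainders are controlled by the estimate following Eq. (7). Identifying $J$ with $a^\dagger$ and $\nabla_J$ with $a$, we obtain

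$$(H_0-z+\lambda A_++\lambda A_-+\lambda^2T)\,\psi=\lambda^2e+O(\lambda^3).\tag{13}$$

Here $H_0$ is the harmonic excitation energy. The operators $A_+\sim\frac12Va^\dagger a^\dagger a$ and $A_-\sim\frac12\bar Va^\dagger aa$ have kernels multiplied by $1\mp\Omega/(\omega_j+E_2)$, where $\Omega=\omega_j-E_2$. These factors are bounded and equal one at resonance. The terms of $T$ are listed in Table 1.

**Table 1.** Terms of order $\lambda^2$ in Eq. (13), classified by the numbers of incoming and outgoing phonons.

| Origin | Types |
|---|---|
| Quartic vertex $Q$ | 1→1, 1→3, 2→2, 3→1 |
| Order-$\lambda$ part of Eq. (10) | 1→1, 1→3 |
| Eq. (12) inserted in $\langle\ell_X,J\rangle\partial_XG$ | 1→3, 2→2 |
| Eq. (12) inserted in $\partial_X\partial_XG$ | 1→1, 2→2, 3→1 |

In each term, an external line contributes at most $C\sqrt\omega\,e^{-\omega|\tau|}$ and an internal line at most $C\omega e^{-\omega|\tau-\tau'|}$. The inner time integral is therefore bounded. The outer one is bounded because of the factor $\omega J$ in Eq. (11). So every kernel is bounded by $C\prod_{\rm ext}\sqrt\omega$, and the 1→1 kernel $m(\mathbf k)$ is continuous by dominated convergence. We call a momentum-conserving operator of these four types, with these two properties, *admissible*. The operator $T$ is also real in position space.

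At fixed $\lambda$, we now let $L\to\infty$ along a subsequence on which every $\psi_n$ converges when paired with continuous test functions. The kernels are bounded and almost everywhere continuous, so their Riemann sums converge. (A line whose momentum is identically zero is evaluated at zero.) Equation (13) and the norm bounds thus hold in infinite volume.

Next we remove the nonresonant vertices. Put $\delta_1=\delta/6$ and split $A=A_++A_-$ into $A^{\rm r}+A^{\rm nr}$, using a smooth cutoff equal to one for $|\Omega|\le\delta_1$ and zero for $|\Omega|\ge2\delta_1$. Solve $[H_0,Z]=A^{\rm nr}$ by dividing the kernels by the energy transfer. Then $\varphi=(1+\lambda Z+\frac12\lambda^2Z^2)\psi$ satisfies Eq. (13) with $A^{\rm r}$ in place of $A$ and with $[Z,A^{\rm r}+\frac12A^{\rm nr}]$ added to $T$. This commutator is real and admissible.

The equation shows that $\varphi$ is $O(\lambda)$ where $|H_0-\omega_0|>\delta_1$, and hence $O(\lambda^2)$ where $|H_0-\omega_0|>3\delta_1$. We may therefore cut off the parent frequency smoothly between $\omega_0+5\delta_1$ and $\omega_0+\delta$, at a cost $O(\lambda^3)$. From now on $A_\pm$ and $T$ denote the modified operators, so that (H2) applies to every vertex. Writing $R=(H_0-z)^{-1}$, we have

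$$f_n:=\lambda^{-1}A_-\varphi_{n+1}+(T\varphi)_n,\qquad\varphi_n=-\lambda RA_+\varphi_{n-1}-\lambda^2Rf_n+O(\lambda)\quad(n\ge2).\tag{14}$$

The operator bounds that we need involve only harmonic propagation, and hold in every sector of fixed total momentum. Let $\mathfrak a=\sqrt\omega\,a$, so that $\|\mathfrak a^pf\|\le\|H_0^{p/2}f\|$. Every external line carries a factor $\sqrt\omega$. Hence the following constants are **independent of the phonon number** on states with $H_0\le3\omega_0$. Without this restriction they grow at most as a power of $n$.

Let $A_\pm^\varepsilon$ include a further smooth cutoff, equal to zero for $\varrho\le\varepsilon$ and one for $\varrho\ge2\varepsilon$. Perturbation theory for isolated eigenvalues allows us to choose it so that its derivatives, and those of the branches on its support, are bounded by powers of $1/\varepsilon$.

At fixed pair momentum, Plancherel's theorem in $t$ and the Schwarz inequality on each surface of constant $E_2$ bound $\int dt\,|\int d\mathbf q\,v\,e^{-itE_2}f|^2$ by $2\pi\|f\|^2$ times the supremum of the weighted two-phonon density. Applying this to $\mathfrak a^2f$ and using (H2), we find, for $\mathcal A=A_-$ or $A_+^*$,

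$$\int dt\,\|\mathcal Ae^{-itH_0}f\|^2\le C\|f\|^2,\qquad\int dt\,\|(\mathcal A-\mathcal A^\varepsilon)e^{-itH_0}f\|^2\le C\varepsilon^\alpha\|f\|^2.\tag{15}$$

By Fourier transformation,

$$\|\mathcal AF(H_0)\|\le C\|F\|_{L^2},\qquad\|A_-F(H_0)A_+\|\le C\|F\|_{L^1}.\tag{16}$$

Normal ordering gives $A_-e^{-itH_0}A_+=M(t)+N(t)$, where $N$ has no contraction and $M$ has one or two. The uncontracted part obeys

$$|\langle f',N(t)f\rangle|\le C\,\|v\,e^{itE_2}\mathfrak a^3f'\|\,\|v\,e^{-itE_2}\mathfrak a^3f\|,\tag{17}$$

where the cut-off vertex $v$ acts on two of the three extracted phonons. Both factors are square integrable in $t$, as in Eq. (15).

With the vertices $A^\varepsilon_\pm$, the contracted part obeys

$$\|M^\varepsilon(t)\|\le C\varepsilon^{-C}(1+t)^{-3/2}.\tag{18}$$

For two contractions this follows by integration by parts, since $|\nabla_{\mathbf q}E_2|\ge\varepsilon$. For one contraction, expand the smooth factors of each vertex in Fourier series in the daughter momenta and the parent frequency. The moduli of the coefficients sum to at most $C\varepsilon^{-C}$. At fixed total momentum, each term is a convolution with $\vartheta(\mathbf q)e^{i\mathbf q\cdot x-it\omega_j(\mathbf q)}$, placed between bounded multipliers. Here $\vartheta$ smoothly restricts the exchanged phonon to the region where its gap and $|\det\nabla^2\omega_j|$ exceed $\varepsilon/2$. The norm of the convolution is the supremum of its Fourier transform, and stationary phase gives Eq. (18).

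Take a smooth dyadic partition of unity $\theta_l$ on $t\ge0$, and put $M_l=\int_0^\infty dt\,\theta_l(t)e^{izt}M(t)$. For $l\ge1$, the Fourier transform of $\theta_le^{izt}$ has bounded $L^1$ norm, uniformly for $\operatorname{Im}z\ge0$. Equations (15)–(18) then give

$$\|M_l\|\le C\varepsilon^{\alpha/2}+C\varepsilon^{-C}2^{-l/2}.$$

Choosing $\varepsilon$ to be a small power of $2^{-l}$ shows that $\sum_lM_l$ converges geometrically, uniformly in $z$. Since $R=i\int_0^\infty e^{izt}e^{-itH_0}dt$, we conclude that

$$\|A_-R\|+\|RA_+\|\le C(\operatorname{Im}z)^{-1/2},\qquad\|A_-RA_+\|\le C.\tag{19}$$

We can now bound the feedback $f_n$, which at first sight is of order $1/\lambda$. For $\beta\ge0$ let $R'=(H_0-z-i\lambda^2\beta)^{-1}$. Solving the equation for $\varphi_{n+1}$ with $R'$ gives, for $n\ge1$,

$$f_n=(T\varphi)_n-i\lambda\beta A_-R'\varphi_{n+1}-A_-R'A_+\varphi_n-\lambda A_-R'f_{n+1}+O(\lambda).\tag{20}$$

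By Eq. (19), $\|f_n\|\le C_n(1+\sqrt\beta+\|f_{n+1}\|/\sqrt\beta)$. The choice $\beta=1+\|f_{n+1}\|$ yields

$$1+\|f_n\|\le C_n\,(1+\|f_{n+1}\|)^{1/2}.\tag{21}$$

Iterate this $p$ times and use the trivial bound $\|f_{n+p}\|\le C_{n+p}/\lambda$. That bound enters with exponent $2^{-p}$ and disappears as $p\to\infty$, while $\sum_p2^{-p}\log C_{n+p}$ converges. Hence $\|f_n\|\le C_n$ **uniformly in $\lambda$**.

For the limit $\lambda\to0$ we consider bounded families of $n$-phonon vectors, with the seminorm $\limsup_{\lambda\to0}\|\cdot\|$. A family $f$ is *on shell* if $(H_0-\omega_0)f\to0$; each $\varphi_n$ is on shell. It is *null* if $\lambda^2Rf\to0$, or equivalently if its part with $|H_0-\omega_0|\le K\lambda^2$ tends to zero for every $K$. In particular, the part of any family with $H_0>2\omega_0$ is null.

For null $f$ and fixed $\beta$ we have $\lambda A_-R'f\to0$, because by Eq. (16) the part outside this window contributes at most $CK^{-1/2}\|f\|$.

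The multiphonon terms of an admissible operator map on-shell families to null ones. Indeed, only the part of the kernel with energy transfer at most $\eta$ matters, for arbitrarily small $\eta$. By (H1) and Dini's theorem, the measure of $\{\mathbf q:|E_2-E|\le\eta\}$ tends to zero with $\eta$, uniformly in $\mathbf k$ and $E$. The restricted kernel therefore has vanishing Hilbert–Schmidt norm, uniformly in the total momentum of the phonons involved.

Let $Y_n$ be the distance of $f_n$ from the null families. In Eq. (20) we may now use $\limsup\|\varphi_n\|\le1$ and the constants that are independent of $n$. This gives $1+Y_n\le C(1+Y_{n+1})^{1/2}$. Since $Y_n\le C_n$, iteration shows that

$$\sup_nY_n<\infty.\tag{22}$$

It remains to exclude recombination. A *pair functional* is a map $bf=\int d\mathbf q\,b(\mathbf q,\mathbf k-\mathbf q)f(\mathbf q,\mathbf k-\mathbf q,\dots)$ acting on two phonons in specified branches, with a continuous kernel compactly supported in $\{\varrho>0\}$. The relative velocity does not vanish on the support. Hence $b$ satisfies the first bound in Eq. (15), with a constant controlled by its support and supremum.

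Call an on-shell family $g$ *outgoing* if, for all pair functionals $b$ and all $s<\infty$,

$$\int_0^{s/\lambda^2}dt\,\|b\,e^{-itH_0}g\|^2\to0.\tag{23}$$

For $n=1$ this condition is empty. Outgoing families form a closed subspace, and it suffices to test smooth $b$. An outgoing $g$ has the following four properties.

*(i) $\lambda A_-Rg\to0$, and $\lambda^2Rg$ is outgoing.* Each vertex of $A_-^\varepsilon$ is a finite sum of pair functionals followed by bounded multipliers. By Eq. (15), Eq. (23) therefore also holds with $A_-$ in place of $b$. Both assertions follow from the time integral for $R$, whose part beyond $s/\lambda^2$ is suppressed by $e^{-\nu s}$.

*(ii) $\lambda RA_+g$ is outgoing.* It is on shell because $(H_0-z)\lambda RA_+g=\lambda A_+g\to0$. By Eqs. (15) and (16), it suffices to treat $A_+^\varepsilon$. We have

$$b\,e^{-itH_0}\lambda RA_+^\varepsilon g=i\lambda\int_0^\infty dt'\,e^{izt'}\,b\,e^{-i(t+t')H_0}A_+^\varepsilon g.$$

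If $b$ acts on one or both of the newly created phonons, the proof of Eq. (18) bounds the result by $C_\varepsilon\lambda(1+t)^{-1/2}$. This contributes at most a constant times $\lambda^2\log(1/\lambda)$ to Eq. (23). If $b$ acts on neither, it can be moved past $A_+^\varepsilon$. The dual form of Eq. (15) then bounds the squared norm by

$$C\lambda^2\int_0^\infty dt'\,e^{-2\lambda^2\nu t'}\,\|b\,e^{-i(t+t')H_0}g\|^2.$$

This is $o(\lambda^2)$ uniformly for $t\le s/\lambda^2$, as required.

*(iii) An admissible operator maps $g$ to an outgoing family plus a null one.* Only the 1→1 kernel $m$ remains to be considered. Choose $\eta\to0$ so slowly that $\eta\ge\lambda$ and the part of $g$ with $|H_0-\omega_0|>\eta/2$ tends to zero. Let $m^\eta$ be the sum of $\Pi_jm\Pi_{j'}$ over $|\omega_j-\omega_{j'}|\le\eta$. The remainder $m-m^\eta$ moves the energy away from $\omega_0$ by at least $\eta/2$, and so produces a null family.

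The part $m^\eta$ keeps $g$ on shell. On a phonon not involved in $b$, it changes the integrand of Eq. (23) by at most a bounded factor. On a phonon involved in $b$, it equals $\Pi_jm\Pi_j$ once $\eta$ is below the gap on the support of $b$. It then commutes with $H_0$ and merely turns $b$ into another pair functional.

*(iv) $A_-RA_+g$ has distance zero from the sums of outgoing and null families.* The contribution of $N(t)$ tends to zero by Eqs. (17) and (23). The series $\sum_lM_l$ can be truncated with an arbitrarily small error in norm. For bounded $t$ we have $e^{i(z-H_0)t}g-g\to0$. The truncated sum therefore acts on $g$, up to a vanishing error, as a fixed admissible operator, and (iii) applies.

Let $d_n$ be the distance of $\varphi_n$ from the outgoing families. Let $h_n$ be the distance of $f_n$ from the sums of outgoing and null families. Then $d_1=0$, $d_n\le1$, and $\sup_nh_n<\infty$ by Eq. (22). Apply (i)–(iv) and Eq. (19) to Eq. (14), and to Eq. (20) with $\beta=0$. For $n\ge2$ this gives

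$$d_n\le C\nu^{-1/2}d_{n-1}+\nu^{-1}h_n,\qquad h_n\le Cd_n+C\nu^{-1/2}h_{n+1},\tag{24}$$

with $C$ independent of $n$ and $\zeta$. Taking suprema over $n\ge2$ shows that $d_n=h_n=0$ once $\nu$ exceeds a fixed constant.

In particular, $\lambda A_-Rf_2\to0$. Project the $n=1$ equation onto the multiplet and use Eq. (20). Since $\varphi_1=\psi_1+O(\lambda)$ is on shell, we obtain

$$\big(m(0)-A_-RA_+-\zeta\big)\psi_1=e+o(1).\tag{25}$$

On the multiplet, $A_-RA_+=\int dE\,\rho(E)/(E-z)$. The matrix $\pi\rho(E)$ is real. It is given by Eq. (2) at energy $E$, times a smooth factor equal to one at $\omega_0$. On one-phonon states $N=0$, so the uniform convergence of $\sum_lM_l$ makes this integral continuous up to the real axis. This also shows that Eq. (2) is well defined. The limit of the integral is a real matrix plus $i\Gamma$. Because $m(0)$ is real, Eq. (25) becomes

$$\psi_1\to(\Delta-i\Gamma-\zeta)^{-1}e\tag{26}$$

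for all sufficiently large $\nu$, with $\Delta$ real and independent of the subsequences chosen. The exact resolvent matrix and $\Gamma$ are symmetric, so $\Delta$ is symmetric too.

The left side of Eq. (26) is the Stieltjes transform of the rescaled spectral measure, whose total mass tends to the identity matrix. Convergence on an open set of $\zeta$ therefore implies weak convergence of the measures. Their Fourier transforms converge uniformly on every bounded interval of $s$, to $e^{-s(\Gamma+i\Delta)}$ for $s\ge0$. At fixed $\lambda$, the finite-volume measures are tight, since $\mathbb E[y\mathcal Ly]=\omega_0$. The argument thus applies to a subsequence of any sequence $L\to\infty$, which proves Eq. (4). ∎

The hypotheses can be checked by hand in a crystal that has both acoustic phonons and a decay cascade. Take a cubic lattice with three atoms per cell, described by a center-of-mass vector $u^{(0)}$ and two internal vectors $u^{(1)},u^{(2)}$. For $p=0,1,2$ and small $\mu>0$, let

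$$\omega_{(p)}^2=p^2\mu^2+\sigma(\mathbf k),\qquad\sigma=\sum_i4\sin^2(k_i/2),\qquad P=(u^{(2)}\!\cdot u^{(1)})\,\Theta+u^{(1)}_1\Theta^2,$$

where $\Theta$ is the lattice divergence of $u^{(0)}$. Choose $Q$ to ensure convexity, and take $\omega_0=2\mu$.

If a pair energy were constant on a set of positive measure, analyticity would make it constant everywhere. At $\mathbf q=0$ its first term is minimal, so the second would be maximal, forcing $\mathbf k=(\pi,\pi,\pi)$. The sum is then a strictly concave function of $\sigma(\mathbf q)$, a contradiction. This proves (H1).

All momenta relevant to (H2) are of order $\mu$, and after rescaling the branches tend to $(p^2+k^2)^{1/2}$. Of the processes allowed by $P$, only $2\to1+0$ and $1\to0+0$ come near resonance. In both, the acoustic daughters have nonzero momentum and the two group velocities differ. Moreover, with $c_i=\cos q_i$,

$$\det\nabla^2\omega_{(p)}=\omega_{(p)}^{-5}\,c_1c_2c_3\Big[p^2\mu^2-\sum_i(1-c_i)^2/c_i\Big],$$

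which is nonzero for these daughters when $\mu$ is small. Hence $\varrho$ is bounded below near resonance, and the coarea formula gives (H2) for small $\delta$. In this crystal $\Gamma>0$, and the emitted $u^{(1)}_1$ phonon itself decays at a rate of order $\lambda^2$.

The three-phonon formula is thus the exact leading decay rate at zero temperature, and it governs the whole rescaled line shape. Subsequent decays of the emitted phonons and higher anharmonic terms leave this rate unchanged. The theorem gives no rate of convergence in $\lambda$ and does not cover positive temperature or long-range forces. We have not verified (H1) and (H2) for the density-functional force constants of C, Si, or Ge. Both conditions involve only the dispersion relations and cubic couplings that such calculations already provide.
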